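\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ps}{\mathcal{M}}
\newcommand{\ma}{\mathcal{F}}
\newcommand{\ds}{\mathcal{N}}
\newcommand{\si}{\mathcal{S}}
\newcommand{\qf}{\mathcal{Q}}
\newcommand{\proof}{\noindent\textsc{Proof.} }
\newcommand{\qed}{\hfill{\small Q.E.D.}\par\medskip}

\begin{document}

\title{\textbf{A hyperbolic and ergodic billiard\\ with smooth boundary}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The standard constructions of chaotic billiards in bounded planar domains
need corners or jumps of the curvature. We construct a bounded planar domain
with $C^\infty$ boundary whose billiard is ergodic, has nonzero Lyapunov
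exponents almost everywhere, and has a Bernoulli collision map. The table is
multiply connected. Its focusing arcs are nearly flat and their curvature
fades to zero at the ends, where the defocusing mechanism cannot work.
Instead, a system of mirrors superimposes each focusing arc on a congruent
dispersing arc, so that the dangerous reflections cancel. Ergodicity is
obtained by showing that invariant sets have finite perimeter.
\end{abstract}

\section{Introduction}

Chaotic billiards in the plane are assembled from pieces. Sinai \cite{s} used
dispersing walls, and Bunimovich \cite{b1,b2} discovered that focusing walls
can serve as well. Wojtkowski \cite{w2}, Markarian \cite{m}, Donnay \cite{d}
and Bunimovich \cite{b3} then worked out which focusing arcs may be used and
how far apart they must be placed. The pieces meet at corners or, as in the
stadium, at points where the curvature jumps. This is also true of the later
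examples that escape those rules, such as the asymmetric lemons
\cite{bzz,jz}, whose ergodicity was recently proved by Fan and Hasselblatt
\cite{fh}. On a torus, a Sinai billiard can have a smooth boundary. In the
Euclidean plane, to our knowledge, no bounded table with $C^\infty$ boundary
has been shown to be ergodic, or to have nonzero Lyapunov exponents almost
everywhere. Singular points of the boundary are sometimes regarded as
unavoidable; see, e.g., the discussion of domains with corners in \cite{tz}.

There are good reasons for this. The outer boundary of a smooth bounded table
must be focusing somewhere. If its curvature is positive everywhere,
Lazutkin's caustics \cite{la} rule out ergodicity. Otherwise the curvature of
some focusing arc decays to zero. This removes the caustics \cite{ma}, but it
makes the radius of curvature unbounded, so that no table is large enough for
the defocusing mechanism. Between the reflections that are too weak to focus
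a beam and those that focus it well before the next obstacle, there are some
that focus it right on that obstacle, and these tend to produce elliptic
orbits. Bunimovich and Grigo have shown that elliptic orbits do appear for
arcs that are not absolutely focusing \cite{bg1} and for smoothed stadia with
suitable flat sides \cite{bg2}; see also \cite{g}.

Bussolari and Lenci \cite{bl} addressed the problem of a large radius of
curvature. They observed that a nearly flat focusing arc behaves like a
neutral wall for all but the nearly grazing trajectories, and they sent the
latter through long corridors. Their arc has constant curvature and their
table has corners. We start from the same observation, let the curvature go
all the way to zero, and give a positive answer to two questions:
\begin{enumerate}
\item Can a bounded planar table with $C^\infty$ boundary be hyperbolic?
\item Can it be ergodic?
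\end{enumerate}

\begin{theorem}\label{thm-main}
There is a bounded connected domain in $\R^2$ with $C^\infty$ boundary whose
billiard has a positive Lyapunov exponent almost everywhere. Its billiard
flow is ergodic and its collision map is Bernoulli.
\end{theorem}

By \cite{zz}, the Dirichlet eigenfunctions of this smooth domain
equidistribute along a subsequence of density one.

The idea is as follows. For a grazing trajectory, the only harmful
reflections on a focusing arc are the first and the last. We remove them
optically. Elsewhere in the table we place a convex obstacle, the
\emph{plate}, whose face is a copy of the arc seen from the other side. A
\emph{relay} of mirrors forms an image of the plate exactly on top of the
arc. A grazing ray is first dispersed by the plate and then focused by the
arc, at corresponding points and by the same amount. The relay needs focusing
mirrors of its own, and for these we use the same arc, many times, at almost
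normal incidence. The rest of the table is filled with tiny dispersing discs,
which reduce hyperbolicity to the absence of conjugate points between discs.

For ergodicity we use Hopf's method and the classical estimate on short
unstable manifolds. In place of the covering argument of Sinai and Chernov
\cite{sc,lw}, we deduce from that estimate that an invariant set has finite
perimeter. Since the map stretches the boundary of the set, the perimeter
must vanish.

Our table has a great many holes, it is not analytic, and the plates must be
positioned exactly. We do not know whether a $C^\infty$ simply connected
table can be ergodic.

\medskip
The paper is organized as follows. Section \ref{sec-prel} fixes the notation
and the results quoted from the general theory. Section \ref{sec-opt}
contains three lemmas of geometrical optics. The table is defined in Section
\ref{sec-table}. We prove that it is hyperbolic in Section \ref{sec-hyp} and
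ergodic in Section \ref{sec-erg}.

\section{Preliminaries}\label{sec-prel}

Let $\Omega\subset\R^2$ be a compact connected region with $C^\infty$
boundary $\Gamma$. As in \cite{bl}, the curvature $k$ is positive at focusing
points and negative at dispersing points. The collision space
$\ps=\Gamma\times[-\pi/2,\pi/2]$ has coordinates $(s,\alpha)$, the arclength
and the angle with the inner normal. The collision map $\ma$ preserves
$d\mu=\cos\alpha\,ds\,d\alpha$. Every contact with $\Gamma$ counts as a
collision, and a piece of trajectory is \emph{regular} if all its collisions
are transversal. The map $\ma$ is smooth off the null set $\si$ where the
present or the next collision is tangential. The billiard is
\emph{hyperbolic} if its larger Lyapunov exponent is positive almost
everywhere.

Our boundary will consist of finitely many graphs of functions obtained from
rational functions by taking roots, exponentials and primitives. We call a
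set \emph{tame} if it is definable in the Pfaffian closure of the real field.
This structure contains all those functions and is o-minimal \cite{sp}. Thus
$\Gamma$ is tame, and so is any subset of $\ps$ defined by the occurrence of
a tangency within a given number of collisions. By cell decomposition and the
monotonicity theorem \cite{vdd}, a bounded tame null subset of the plane is a
finite union of points and monotone arcs. In particular,
\begin{equation}\label{tame}
\mbox{its $\delta$-neighborhood has area } O(\delta).
\end{equation}

The theory of Katok and Strelcyn \cite{ks} applies to a measure-preserving
map if the $\delta$-neighborhood of its singular set has measure
$O(\delta^a)$ and its first two derivatives are bounded by a negative power
of the distance to that set, and likewise for the inverse. Since our boundary
has infinitely flat points, we check this directly.

\begin{lemma}
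If $\Gamma$ is smooth and tame, $\ma$ satisfies these conditions.
\end{lemma}

\proof The first condition is (\ref{tame}). Write
$\ma(s,\alpha)=(s',\alpha')$. The usual formula for $D\ma$ \cite{cm} gives
$\|D\ma\|\le C/\cos\alpha'$, $\|D^2\ma\|\le C/\cos^3\alpha'$ and
$|\det D\ma|=\cos\alpha/\cos\alpha'$. Hence
$|\nabla\alpha'|\ge c\cos\alpha$. Start from a point at distance $\delta$
from $\si$ and follow $\pm\nabla\alpha'$ for a length $\delta/2$. The angle
$\alpha'$ changes by at least $c\delta^2$ without reaching $\pm\pi/2$. So
$\cos\alpha'\ge c\delta^2$ at the starting point. The inverse is handled by
time reversal. \qed

For a hyperbolic billiard of this kind we may therefore use the following
facts.
\begin{itemize}
\item[(P1)] Almost every point has smooth local stable and unstable
manifolds, tangent to the Oseledets directions. Their forward, respectively
backward, iterates are smooth curves whose lengths tend to zero \cite{ks}.
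\item[(P2)] These laminations are absolutely continuous \cite{ks}. A null set
meets almost every unstable manifold in a set of zero length, and the stable
manifolds that cross a transversal curve in a set of zero length fill a null
set.
\item[(P3)] If all powers of $\ma$ are ergodic, then $\ma$ has the K-property
\cite{ks} and is Bernoulli \cite{ch,ow}.
\end{itemize}

\section{Geometrical optics}\label{sec-opt}

An infinitesimal beam is described by its Jacobi field $J$, the transversal
displacement, with signs chosen so that $J$ is continuous. Along a flight $J$
is affine, and its zero on the supporting line is the \emph{focus}. At a
reflection making an angle $\theta$ with the wall, $J'$ changes by
$-2kJ/\sin\theta$. We call $p=2|k|/\sin\theta$ the \emph{power} of the
reflection. So $B=J'/J$ increases by $p$ at a dispersing wall and decreases
by $p$ at a focusing one. The beam is \emph{diverging} if $B>0$, that is, if
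the focus lies behind. A diverging beam remains so through flights and flat
or dispersing reflections. For the beam associated with a vector
$(ds,d\alpha)$, the values after and before the collision satisfy
\begin{equation}\label{bpm}
B^\pm\cos\alpha=\frac{d\alpha}{ds}\mp k .
\end{equation}
See \cite{w2,cm} for all this.

We now fix the shape of the focusing arc. Let $\psi$ be the even function on
$(-1,1)$ that vanishes on $[0,1/2]$ and equals
$\exp\big(\frac1{1-x}-\frac1{x-1/2}\big)$ on $(1/2,1)$. A direct computation
gives $\psi''\ge|\psi'|$. Define $f$ by
\[
f(0)=f'(0)=0,\qquad f''=e^{-\psi}\ \mbox{ on }(-1,1),\qquad
f''=0\ \mbox{ elsewhere}.
\]
Then $f$ is smooth, even and convex, and $f(x)=x^2/2$ for $|x|\le1/2$. It is
affine for $|x|\ge1$, with slopes $\pm\sigma$, where $1/2<\sigma<1$.

Let $\eps>0$ be small. \emph{We write $(x,y)$ for the point with Cartesian
coordinates $(x,\eps y)$.} Slopes are measured as $dy/dx$, whereas lengths
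and angles are Euclidean. Let $\hat W$ be the curve $y=f(x)$ and $W$ its part
with $|x|\le2$. The latter consists of the \emph{arc} $|x|<1$ and of two flat
\emph{floors}. The line $y=\ell(x)$ that contains the left floor is the
\emph{axis}. The \emph{level} of a point is $y-\ell(x)$, and
$\bar f=f-\ell\ge0$ is the level of $\hat W$. A line of level $a+bx$ is
denoted $z=(a,b)$, and $b$ is its \emph{tilt}.

The first lemma shows that the intermediate reflections of a grazing
trajectory do no harm. It is a Sturm comparison argument, in the spirit of
the curvature conditions of \cite{w2,m}.

\begin{lemma}\label{lem-gal}
Let $\eps\le1/2$, and let $q_0,\dots,q_{m+1}$, $m\ge1$, be consecutive
transversal collisions of a trajectory that moves to the right above
$\hat W$. A Jacobi field with no zero on the chord $(q_0,q_1]$ has a zero on
the open chord $(q_m,q_{m+1})$. Moreover, the collisions of a trajectory with
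$\hat W$ cannot accumulate.
\end{lemma}

\proof Put $\varphi=\eps f$. Let $\omega_i$ be the inclination of $\hat W$ at
$q_i$, $\theta_i$ its angle with the trajectory, $\tau_i=|q_{i+1}-q_i|$, and
$v_i=\sin\theta_i/\cos\omega_i>0$. We claim that, for $1\le i\le m$,
\begin{equation}\label{super}
\frac{v_{i-1}+v_i}{\tau_{i-1}}+\frac{v_i+v_{i+1}}{\tau_i}\le p_iv_i .
\end{equation}
Drop the index $i$, and let $x$ and $x\pm t_\pm$ be the abscissas of $q_i$
and $q_{i\pm1}$. Then $|x|<1$, and by symmetry we may assume $x\le0$, so that
$\lambda:=-\psi'(x)\ge0$. Set
\[
w_\pm(t)=\varphi(x\pm t)-\varphi(x)\mp\varphi'(x)t,\qquad
e_\pm=\frac{w_\pm(t_\pm)}{t_\pm}
=\frac{\sin\theta}{\cos\omega\cos(\omega\pm\theta)} .
\]
By trigonometry, (\ref{super}) is the inequality
\begin{equation}\label{super2}
\sum_\pm\cos^2(\omega\pm\theta)\,\frac{w_\pm'(t_\pm)}{t_\pm}
-2\varphi''(x)\cos^2\omega\le0 .
\end{equation}
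From $\psi''\ge|\psi'|$ we get $w_+'''\le\lambda w_+''$ and
$w_-'''\le-\lambda(1+t)w_-''$ for $t\ge0$. Integrating twice,
\[
\frac{w_+'(t_+)}{t_+}\le\varphi''(x)+\lambda e_+,\qquad
\frac{w_-'(t_-)}{t_-}\le\varphi''(x)-\lambda e_-
-\frac{\lambda}{t_-}\int_0^{t_-}t\,(t_--t)\,w_-''(t)\,dt .
\]
The density $(t_--t)w_-''(t)$ has mass $e_-t_-$ and is at most $\eps t_-$.
Its first moment is therefore at least $e_-^2t_-/2\eps$. Substituting, the
left side of (\ref{super2}) is at most
\[
-\sin^2\theta\,\Big(2\varphi''(x)\cos2\omega+2\lambda\tan\omega
+\frac{\lambda}{2\eps}\Big),
\]
which is nonpositive because $|\tan\omega|\le\eps\le1/2$. The claim follows.

The numbers $u_i=\pm(-1)^iJ(q_i)$ satisfy (\ref{super}) with equality. By
hypothesis we can choose the sign so that $u_0\le0<u_1$. If $u_i>0$ and
$u_{i-1}/u_i\le v_{i-1}/v_i$, comparison with (\ref{super}) gives
$u_{i+1}/u_i\ge v_{i+1}/v_i>0$. By induction $u_m$ and $u_{m+1}$ are
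positive, so $J$ changes sign on the last chord.

Finally, collisions cannot accumulate at a point of positive curvature
\cite{h}. Where $x\ge0$ the function $\varphi''$ is nonincreasing and
$\omega\ge0$, so that
$\varphi''(x)t_-/2\le e_-\le e_+\le\varphi''(x)t_+/2$. Thus the steps
$t_\pm$ do not decrease as the trajectory approaches the end of the arc. \qed

The second lemma is the cancellation on which the construction rests. The
point is that the estimate is uniform, although the two powers are unbounded.

\begin{lemma}\label{lem-cancel}
Let $\Phi$ be a map of lines, defined for $|z|\le Z$, with
\begin{equation}\label{phi}
\Phi(0)=0,\qquad D\Phi(0)=I,\qquad\|D^2\Phi\|\le\eta,
\end{equation}
where $\eta$ is small. Suppose that $z$ has nonnegative level at $x=-2$ and
then crosses $W$ transversally, from above to below, at $q$. Then
$z'=\Phi(z)$ crosses $\hat W$ in the same way at a point $q'=q+O(\eta)$.

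Let a ray be reflected into $z'$ by the lower side of $\hat W$ at $q'$, be
transferred to $z$ by $\Phi^{-1}$, and be reflected by the upper side of $W$
at $q$. The matrix that carries $(J,J')$ from just before the first
reflection to just after the second is $I+O(\eta)$. The constants depend only
on $Z$.
\end{lemma}

\proof Let $x$ be the abscissa of $q$ and $\vartheta=\bar f'(x)-b>0$. If
$b\le0$, both $|b|$ and $\bar f'(x)$ are at most $\vartheta$. If $b>0$, then
$b(x+2)\le\bar f(x)\le(x+1)\bar f'(x)$, so $b\le\frac34\bar f'(x)$ and
$\vartheta\ge\frac14\bar f'(x)$. Since $a=\bar f(x)-bx$, in both cases
$|z|+\bar f'(x)\le C\vartheta$. A nonnegative function with bounded second
derivative dominates the square of its first derivative, up to a constant.
Applying this to $\bar f'$,
\begin{equation}\label{glaeser}
\bar f''(x)^2\le C\vartheta .
\end{equation}
Now $z'-z=O(\eta\vartheta^2)$. So $z'$ crosses $\hat W$ at an abscissa
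$x'=x+O(\eta\vartheta)$, and the corresponding quantity $\vartheta'$
satisfies
\[
\vartheta'-\vartheta=O\big(\eta\vartheta(\bar f''(x)+\vartheta)\big).
\]
The power at $q$ is $p=2\chi\bar f''(x)/\vartheta$, where
$\chi=1+O(\eps^2)$ is a smooth function of the slopes of $z$ and $W$. The
same formula gives the power $p'$ at $q'$. By (\ref{glaeser}),
\[
p'-p=O(\eta)\big(1+\bar f''(x)^2/\vartheta\big)=O(\eta),\qquad
(1+p^2)\,\vartheta=O(1).
\]
The transfer from $q'$ to $q$ acts on $(J,J')$ by a matrix $I+E$ with
$E=O(\eta\vartheta)$. Hence
\[
\begin{pmatrix}1&0\\-p&1\end{pmatrix}(I+E)
\begin{pmatrix}1&0\\p'&1\end{pmatrix}
=\begin{pmatrix}1&0\\p'-p&1\end{pmatrix}+O\big((1+p^2)\|E\|\big)=I+O(\eta).
\]
\qed

The third lemma provides the map $\Phi$. In Cartesian coordinates, consider
the parabolic mirror of unit curvature at its vertex. A \emph{relay} is a
polygonal path made of $K+1$ \emph{legs} of lengths $t_0,\dots,t_K$.
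Consecutive legs meet at the vertex of the parabola, where the path is
reflected with angles of incidence $\beta_1,\dots,\beta_K$. These reflections
are the \emph{passes}. Within a leg the path may be folded by flat mirrors,
which we always unfold. Describe the lines near either end of the path by
their offset $h$ at the endpoint and their angle $\theta$ with the path. Let
$G$ be the map from incoming to outgoing lines. It depends only on the $t_j$,
the $\beta_j$ and the parities of the numbers of flat mirrors.

\begin{lemma}\label{lem-relay}
Given $K\ge3$ and $\eta>0$, for all small enough $\beta_j$ there are lengths
$t_j$ with the following properties.
\begin{itemize}
\item[(a)] $G(0)=0$, $DG(0)=\pm I$ and $\|D^2G(0)\|<\eta/2$.
\item[(b)] The field with $J=0$, $J'=1$ at the beginning of the path
satisfies $0<J<2/K$ strictly between the ends. Hence no two points of the
path are conjugate, except its two ends.
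\item[(c)] The total length is less than $5/K$, and $t_j\ge K^{-2}$.
\end{itemize}
\end{lemma}

\proof Start with $\beta_j=0$, so that every pass has power $2$, and take half
a period of a periodic lens guide \cite{kl}. Namely, put $\nu=\pi/K$,
$t=1-\cos\nu$, $t_0=t_K=t/2$, and $t_j=t$ otherwise. The transfer matrix is
the $K$-th power of a matrix of trace $2\cos\nu$, so it equals $-I$. At the
$j$-th pass the field in (b) has the value
$\sin(\nu/2)\sin((j-\frac12)\nu)$. The last assertion of (b) is Sturm's
separation theorem. By symmetry $G$ is odd, so $D^2G(0)=0$.

The derivative of the transfer matrix with respect to $t_j$ is, up to a
translation in $SL_2(\R)$, a nilpotent matrix whose kernel is the field that
is constant on the $j$-th leg. For $j=0,1,2$ these kernels are distinct, so
the three derivatives span the tangent space of $SL_2(\R)$. By the implicit
function theorem we can keep the matrix equal to $-I$ for small $\beta_j$ by
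adjusting $t_0,t_1,t_2$. The other properties persist. \qed

\section{The table}\label{sec-table}

The constants $H,X,K$ (large) and $\eta,\eps,\rho,r$ (small) are chosen in
this order. Constants implied by $O(\eta)$ depend on $H,X,K$ only.

\medskip\noindent\textbf{The outer wall.} Let $g(t)=0$ for $t\le0$, and let
$g$ be smooth with $g''(t)=e^{-1/t}/100$ for $t>0$. A \emph{corner piece} is
the curve
\[
y=f(x)-g(|x|-2),\qquad|x|\le10,
\]
with the table above it. It consists of $W$ and two dispersing \emph{bends},
and it turns by an angle larger than $0.8\,\eps$. Place a copy at each vertex
of a regular polygon with sides of length $1/\eps$ and exterior angles close
to $\eps/2$. The corner pieces turn more than the polygon does, so
consecutive copies can be joined smoothly by nearly straight dispersing arcs.
This gives a smooth Jordan curve.

The rest of the construction is repeated at both sides of each corner piece.
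We describe the left side. On the right side, level, tilt and axis are
defined by mirror symmetry.

Put $d=g(1/20)$. Fix $b_*\in(0,d/7)$ with $\bar f(-19/20)>4b_*$. Let $H$ be a
large absolute constant, define $X_0>10$ by $\bar f(X_0)=H+1$, and choose
\begin{equation}\label{const}
X>\max\{X_0+3,\ 3H,\ 1+(H+2)/b_*\},\qquad K\ge100H .
\end{equation}

\medskip\noindent\textbf{The relay.} Enlarged by the factor $1/\eps$, the
parabola of Lemma \ref{lem-relay} coincides with $W$ for $|x|\le1/2$. We
realize the enlarged relay as follows, using distinct positive angles
$\beta_j$ for the $2K$ passes of the left and right relays.

The path starts on the axis at $x=0$ and runs leftward along it. At $x=-4$ a
flat mirror deflects it by $60^\circ$ into the table. Two more flat mirrors
bring it to the vertex of the arc for the first pass. Each of the next $K-1$
legs is a triangle of the prescribed perimeter, with one vertex at the vertex
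of the arc and flat mirrors at the other two. The last leg is straight. Each
triangle has a free parameter, which we use to ensure that no two sides
overlap and that no mirror or final endpoint lies on another side. Apart from
its initial piece along the axis, the configuration is a dilation by $1/\eps$
of a fixed one, up to bounded corrections.

The flat mirrors are faces of smooth convex obstacles, strictly convex away
from the face. Each face is slightly wider than the strip, defined below,
that it has to reflect. In particular the mirror at $x=-4$ has size $O(\eps)$
and stays above level $-2d$, so it does not touch the wall. From now on the
flat mirrors are unfolded, and the coordinates $(x,y)$ continue along the
first leg.

\medskip\noindent\textbf{The plate.} At the far end of the relay we set up a
congruent copy of the coordinates $(x,y)$, in which the path arrives along
the axis from the right and ends at $x=0$. We orient the $y$-axis so that the
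sign in Lemma \ref{lem-relay}(a) is $+$. The plate is a smooth convex
obstacle that lies above $\hat W$ and in $x\le X_0+2$. Its boundary contains
the part $-7\le x\le X_0+1$ of $\hat W$, and is strictly convex elsewhere.
The copy of the arc is called the \emph{curved part} of the plate.

Let $\Omega_0$ be the region inside the outer wall, with the plates and the
flat mirrors removed.

\medskip\noindent\textbf{The clear zone.} We define a closed set
$U\subset\Omega_0$ that will be kept free of discs. It is the union of the
flat parts of all obstacles and of the following sets.
\begin{itemize}
\item The \emph{layer} of each corner piece. This is the set of points above
the wall with $|x|\le5$ and $y\le H$, and with level at least $-d$ on each
side. It is bounded by the \emph{ceiling} $y=H$, by the wall for
$|x|\le2+1/20$, by two \emph{sills} at level $-d$, and by two \emph{mouths}
at $x=\pm5$. It is folded at $x=\pm4$.
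\item The \emph{tube} of each relay. This is the strip of Euclidean
half-width $1/4$ about the path, from the mouth $x=-5$ to the line $x=X$ in
the coordinates of the plate. These two lines contain its \emph{end walls}.
\item The \emph{chamber} of each plate. This is the set where $-7\le x\le X$
and the level is at most $\min\{\bar f(x),H+1\}$. For $x\le9$ the level is at
least $-1/\eps$, and for $x>9$ it is at least $-X^2$. The part $x>9$ is the
\emph{neck}, and the side $x=-7$ is the \emph{far wall}.
\end{itemize}
Ceilings, sills and the walls just named are not reflecting; they are merely
boundaries of $U$. The reflecting boundary $\partial\Omega_0$ has negative
curvature outside $U$.

Let $U^\rho$ be the $\rho$-neighborhood of $U$. The tubes have bounded width,
while the sides of the paths have length of order $1/\eps$ and meet at
definite angles. Hence a flight in $U^\rho$ either has bounded length or is
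nearly parallel to a side. In the second case the trajectory keeps following
that path until it ends or comes out of the tube. The extra room where two
strips overlap only lets a trajectory end a bounded distance later, and
$O(\eps)$ later at the folds of the layer. A trajectory that runs along the
protruding part of a flat face misses the tubes or crosses them
transversally. Thus a trajectory in $U^\rho$ either is short and transversal
to the chain
\[
\mbox{chamber --- tube --- layer --- tube --- chamber},
\]
or runs in one direction along a connected part of it. Its length is less
than $1/(5\eps)$. Call a reflection on the wall \emph{steep} if its angle
with the wall is at least $\pi/5$, and \emph{shallow} otherwise. The shallow
reflections on $W$ are consecutive, and the number of all other collisions is
bounded.

Let $\Phi$ be the map, induced by the relay, from lines in the coordinates of
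the corner piece to lines in the coordinates of the plate.

\begin{lemma}\label{lem-image}
For small $\eps$ the following hold.
\begin{itemize}
\item[(a)] $\Phi$ satisfies (\ref{phi}) on any prescribed bounded set of
lines.
\item[(b)] Let a trajectory follow a tube through at least two passes.
Suppose that a nonzero Jacobi field has a focus before the first of these
passes and a focus after the last, each located along the path or at most
$10$ beyond its ends. Then the trajectory makes all $K$ passes, and the
abscissas of the two foci, in the two coordinate systems, differ by
$O(\eta)$.
\end{itemize}
\end{lemma}

\proof In the units of Lemma \ref{lem-relay}, the line $(a,b)$ has
coordinates $(h,\theta)=(\eps^2a,\eps b)$. This holds up to a change of
$(a,b)$ that is the same at both ends and tends to the identity in $C^2$. All
second derivatives of $(\eps^{-2}G_1,\eps^{-1}G_2)$ with respect to $(a,b)$
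tend to zero, except $\partial_\theta^2G_1$. This proves (a).

In (b) the trajectory stays in the tube for a whole leg. So in the same units
its offset and angle are at most $C\eps$, with $C$ depending only on $K$. If
a pass is missing, the two foci are at least one leg apart, and one of them
is at a definite distance from both ends. For small $\eps$ this contradicts
Lemma \ref{lem-relay}(b), by compactness. If all passes are made, the
transfer matrix is $I+O(\eta\eps)$. A focus at abscissa $x=O(1/\eps)$
corresponds to the vector $(-\eps x,1)$, so its image has abscissa
$x+O(\eta)$. \qed

\medskip\noindent\textbf{The discs.} Take closed discs of radius $r<\rho/2$
centered at the points of a triangular lattice of spacing $2.2\,r$. Keep
those that are disjoint from $U\cup\partial\Omega_0$. The table $\Omega$ is
$\Omega_0$ with the interiors of these discs removed. It is compact and
connected, and its boundary is $C^\infty$. All the curves above can be, and
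are, chosen tame.

\begin{lemma}\label{lem-fog}
For small $r$, a trajectory of $\Omega_0$ through a point outside $U^\rho$
enters one of the discs within time $\rho/2$, in the past and in the future.
\end{lemma}

\proof During that time the trajectory meets only strictly dispersing walls.
So it depends continuously on its initial condition and touches the walls at
isolated times. By compactness there is $\rho_1>0$ such that, within time
$\rho/4$, every such trajectory gets to distance $\rho_1$ from
$U\cup\partial\Omega_0$. The full lattice of discs has finite horizon,
because $2.2\sqrt3/2<2$, so every segment of length $Cr$ enters a disc. It
suffices to take $r$ much smaller than $\rho_1$. \qed

Consequently, a trajectory that goes from one disc to the next and has a
focusing reflection lies entirely in $U^\rho$. Also, almost every trajectory
hits the discs, at bounded time intervals.

\section{Hyperbolicity}\label{sec-hyp}

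Given a piece of trajectory, call a nonzero Jacobi field \emph{initial} if it
is focused at the initial point or at most $\rho$ behind it. Call it
\emph{final} if it is focused at the final point or at most $\rho$ beyond it.

\begin{proposition}\label{prop-conj}
Let $\gamma$ be a regular trajectory of $\Omega_0$ of positive length,
contained in $U^\rho$, with endpoints outside $U$. Then no field is both
initial and final.

The same holds if one endpoint is instead a point where $\gamma$ is tangent
to a bend or to the curved part of a plate, and the field is required to be
focused at that point.
\end{proposition}

\proof Suppose that $J$ is initial and final. Then $\gamma$ has a focusing
reflection, for otherwise $J$ would diverge all along. The situation is
symmetric under time reversal. We treat an initial tangency as a dispersing
reflection of infinite power. This is legitimate, since no upper bound on the
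power of a dispersing reflection is assumed below.

\medskip
\noindent(I) \underline{The only focusing reflection is a steep one.} Its
power is less than $4\eps$. The incoming beam has $B>4\eps$, because $\gamma$
is shorter than $1/(5\eps)$. So $J$ diverges all along, a contradiction.

\medskip
\noindent(II) \underline{$\gamma$ involves only one relay.} By this we mean
that $\gamma$ makes at least two passes, has no shallow reflection on the
wall, and does not enter both tubes. Say the relay is the left one, and
orient $\gamma$ away from the plate. The focus of $J$ at the end of $\gamma$
has abscissa at most $6$. Before the first pass, and after the reflection on
the plate if there is one, $J$ is diverging and its focus has abscissa larger
than $-8$. By Lemma \ref{lem-image}(b), $\gamma$ makes all the passes and
both abscissas lie in $(-9,7)$.

Therefore $\gamma$ starts in the chamber and goes through the neck. Its slope
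is bounded, since it stays in the tube. So its line $z$ is bounded in terms
of $X$ and $K$, and for $-10\le x\le-5$ it is within $O(\eps)$ of the axis.
It cannot end on the side of the tube there, so it reaches the line $x=-5$.
We include this situation in the next case.

\medskip
\noindent(III) \underline{$\gamma$ travels along the layer.} Orient $\gamma$
so that it moves to the right in the layer. Its \emph{central part}
$\gamma_0$ begins at the reflection on the left bend, if there is one.
Otherwise it begins at the left mouth or at the initial point of $\gamma$. It
ends in the symmetric way. If $\gamma$ ends on the end wall next to a mouth,
$\gamma_0$ reduces to that point. Let $q_1,\dots,q_n$, $n\ge0$, be the
reflections of $\gamma_0$ on $W$. An endpoint of $\gamma$ that belongs to
$\gamma_0$ has $|x|\le6$. It is either \emph{high}, meaning $y\ge H$, or
\emph{low}, meaning that it lies at $|x|\ge2$ and at level at most $-d$.

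Suppose that $\gamma$ comes through the left mouth, along a line $z$. Then it
has made all the passes and $z$ is bounded. If $\gamma$ involves only one
relay, this was shown in (II). Otherwise $\gamma$ hits the wall or crosses
both mouths, so its tilt is at most $H$ in absolute value. By Lemma
\ref{lem-relay}(b) and (\ref{const}), it then stays within $1/8$ of the path
and clears the bottom of the neck. In either case, $\gamma$ entered the tube
along the line $z'=\Phi(z)=z+O(\eta)$. Let $\xi$ be the abscissa of the focus
of $J$ on $z$. By Lemma \ref{lem-image} there are four possibilities.
\begin{itemize}
\item[(a)] $\gamma$ starts at level at least $H+1$, above the neck. Then
$\xi>8$. The tilt of $z$ is positive, since the mouth is below level $H$.
\item[(b)] $\gamma$ starts below the neck. Then $\xi>8$. In this case
$\gamma$ does not hit the wall.
\item[(c)] $\gamma$ starts at the far wall and is not reflected by the curved
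part of the plate. Then $\xi=-7+O(\eta)$.
\item[(d)] $\gamma$ starts at the far wall and is reflected by the curved
part at a point $q'$. Since $z'$ goes through the neck, its tilt is less than
$b_*$, by (\ref{const}).
\end{itemize}
A reflection on the rounded left end of the plate can only occur within
$\rho$ of the far wall. It does not affect these statements.

\medskip
\noindent(III.1) \underline{The effect of a bend.} Suppose that $\gamma$ hits
the left bend. This happens at an abscissa $-2-t$ with $0<t\le1/10$. We claim
that $J$ is not focused there, and that after the reflection it is focused
behind that point, at an abscissa larger than $-8$. The first assertion also
disposes of a final tangency with that bend.

The claim is clear if $\gamma$ starts in the layer, and in case (c), because
then the incoming beam is diverging.

In case (d), both $z$ and $z'$ have positive tilt. Indeed, the level of $z$
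at $-2-t$ is $-g(t)$, so $|z|\le C(g(t)+|b|)$. At the abscissa
$x'\in(-1,1)$ of $q'$, the level of $z$ is at least $-O(\eta)|z|$. Hence
\[
b\,(x'+2+t)\ge g(t)-O(\eta)(g(t)+|b|).
\]
This forces $b>0$ and $|z|\le Cb$, and so $z'$ has positive tilt too. Next,
$\bar f(x')\le4b_*$, whence $x'<-19/20$. As $\bar f''$ is increasing on
$[-1,0]$, the power at $q'$ is at least
$1.9\,\bar f''(x')/\bar f'(x')\ge1.9/(x'+1)\ge38$. Therefore $\xi>-1.1$.

So in cases (a) and (d) the tilt is positive and the focus is at least $0.9$
ahead of the bend. Since $g''$ is increasing, the power of the bend is at
least $1.9\,g''(t)/g'(t)\ge1.9/t\ge19$. It turns $B\ge-1/0.9$ into $B>17$,
which proves the claim.

\medskip
\noindent(III.2) \underline{$n=0$.} Now $\gamma_0$ lies on a single line. We
claim that the focus of $J$ on this line either has abscissa larger than $8$,
or has abscissa in $(-8,8)$ and lies at or behind the beginning of
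$\gamma_0$. If $\gamma_0$ begins at the mouth, we claim in addition that the
abscissa is not in $[-6,8]$.

In view of (III.1), only case (d) with no reflection on the left bend needs
an argument. We look at where $\gamma_0$ ends.
\begin{itemize}
\item If it ends at a high point, $z'$ has slope of size at least $H/8$. The
power at $q'$ is then $O(1/H)$, and $\xi=-7+O(1/H)+O(\eta)$.
\item It cannot end at a low point on the left, because $z'$ would have tilt
at least $d/7>b_*$.
\item In the remaining cases $z$ passes over the whole of $W$. It then passes
over the arc with a definite margin, so $z'$ misses the curved part of the
plate. This contradicts (d).
\end{itemize}
The claim is proved. Since $J$ is also final, the symmetric statement holds:
the focus has abscissa less than $-8$, or it has abscissa in $(-8,8)$ and
lies at or beyond the end of $\gamma_0$. The two statements are incompatible.

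\medskip
\noindent(III.3) \underline{$n\ge1$.} We show that the entrance of $\gamma_0$
is of one of two types.
\begin{itemize}
\item[(L)] The first line of $\gamma_0$ has positive tilt and crosses the
axis at a point $q_0$ with $x\le-2$. The focus of $J$ on this line is at or
behind $q_0$, or it has abscissa larger than $8$.
\item[(D)] $J$ is diverging right after $q_1$. Unless $\gamma_0$ begins at a
high point, its focus there has abscissa in $(-8,-6)$.
\end{itemize}
If $\gamma_0$ begins at a low point or on the bend, we have (L), by (III.1).
If it begins at the mouth, in case (a), we have (L) again. If it begins at
the mouth in any other case, Lemma \ref{lem-cancel} applies. The reflections
on the plate and at $q_1$ cancel, and the focus after $q_1$ has abscissa
$-7+O(\eta)$. This is (D).

Finally, if $\gamma_0$ begins at a high point, the power at $q_1$ is $O(1/H)$
and the incoming focus is at most $10$ behind $q_1$. This is (D) too. In this
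last case the trajectory leaves $q_1$ with a large slope, so $n=1$ and the
exit is not of type (L).

The exit is classified symmetrically. Consider the sequence $q_1,\dots,q_n$,
with $q_0$ added if the entrance is of type (L), and with the analogous point
$q_{n+1}$ added if the exit is. These are consecutive collisions of a
trajectory above $\hat W$.
\begin{itemize}
\item \emph{At least three points.} $J$ has no zero on the first chord,
except possibly at its initial point. By Lemma \ref{lem-gal} it has a zero
inside the last chord. Both types of exit forbid this.
\item \emph{Two points, types} (D) \emph{and} (D). On the chord $q_1q_2$ the
field would be both diverging and converging.
\item \emph{Two points, types} (L) \emph{and} (D). Then $n=1$ and $\gamma_0$
does not end at a high point. The exit puts the focus on the first line at an
abscissa in $(6,8)$. The entrance puts it at $x\le-2$ or $x>8$. The opposite
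order of the types is symmetric.
\item \emph{One point.} Both types are (D). The field is diverging after
$q_1$, hence also before $q_1$, since that reflection is not dispersing. But
the exit says that it is converging before $q_1$.
\end{itemize}
Every case leads to a contradiction. \qed

Let $\ds\subset\ps$ be the part of the collision space that lies over the
discs, and let $T$ be the first-return map to $\ds$. We use the constant cone
$C=\{ds\,d\alpha\ge0\}$ and the quadratic form $\qf=\cos\alpha\,ds\,d\alpha$;
the method is that of \cite{w1}.

\begin{theorem}\label{thm-hyp}
There are $c,\Lambda>1$ such that, at every point of $\ds$ whose trajectory
is regular up to its return, and for every nonzero $v\in C$,
\begin{equation}\label{cone}
DT\,v\in C':=\{c^{-1}\le d\alpha/ds\le c\},\qquad
\qf(DT\,v)\ge\Lambda^2\qf(v).
\end{equation}
The billiard in $\Omega$ is hyperbolic.
\end{theorem}

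\proof By (\ref{bpm}), $C$ consists of the beams focused at most
$r\cos\alpha$ behind the point of departure. These are initial fields. Let
$\rho'$ be the least distance from a disc to $U$, to $\partial\Omega_0$ or to
another disc. We claim that on arrival
\[
-1/\rho\le B^-\le1/\rho' .
\]
If there is no focusing reflection, the beam diverges all along and the claim
is clear. Otherwise the trajectory lies in $U^\rho$, and Proposition
\ref{prop-conj} gives the lower bound. The upper bound holds as well, for if
the focus lay on the last stretch of length $\rho'$, we could cut the
trajectory there and contradict the same proposition. Now (\ref{bpm}) gives
$d\alpha/ds=1/r+B^-\cos\alpha$, which yields the first part of (\ref{cone}).

In the coordinates $\sqrt{\cos\alpha}\,(ds,d\alpha)$, the matrix $\pm DT$ has
determinant $\pm1$ and positive entries $m_{ij}$. By what we just proved, the
ratio of $m_{11}m_{22}$ to $m_{12}m_{21}$ is bounded above and below. Hence
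both products are at least some $c_0>0$, and
$m_{11}m_{22}+m_{12}m_{21}\ge1+2c_0=:\Lambda^2$. This gives the second part.

So vectors in $C'$ grow exponentially under $T$. The return time to $\ds$ is
integrable and almost every orbit visits $\ds$. Hence $\ma$ has a positive
exponent almost everywhere. \qed

\section{Ergodicity}\label{sec-erg}

Let $\si_T$ be the set of points of $\ds$ whose trajectory has a tangency at
some time between its departure and its return, inclusive. By Lemmas
\ref{lem-gal} and \ref{lem-fog}, $T$ is a local diffeomorphism off $\si_T$.
The number of reflections on an arc is unbounded, so $\si_T$ need not be a
finite union of curves. The next lemma is a substitute for that property.

\begin{lemma}\label{lem-sing}
\begin{itemize}
\item[(a)] There is a tame null set $S\supset\partial\ds$, invariant under
time reversal, with the following property. If a curve starts outside $\si_T$
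and first meets it at $\zeta$, then either $\zeta\in S$, or the image of the
part of the curve before $\zeta$ accumulates on $S$.
\item[(b)] Away from $\partial\ds$, the set $\si_T$ is contained in a
countable union of points and of smooth curves that are nowhere tangent to
$C$.
\end{itemize}
\end{lemma}

\proof (a) Let $N$ exceed the number of collisions between two discs, not
counting the shallow reflections on $W$. Let $S$ be the set of points with a
tangency at the present collision, or among the next $N$ or the previous $N$.
No tangency can occur between two consecutive reflections on $W$. So if
$\zeta\notin S$, its first tangency comes after its passage along $W$. The
regular trajectories that approach it pass closer and closer to this tangency
and reach a disc within $N$ more collisions. Any limit point of their
endpoints has a tangency among its previous $N$ collisions or at the present
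one, so it belongs to $S$.

(b) Consider the first tangency $q$. If the curvature vanishes at $q$, the
trajectory runs along one of finitely many lines, and these account for
finitely many points of $\ds$. Otherwise $q$ lies on a dispersing wall. The
trajectories tangent to that wall near $q$ pull back to a smooth curve in
$\ds$, whose Jacobi field is focused at $q$. Such a field is not initial.
This is clear if there is no focusing reflection before $q$, and otherwise it
follows from Proposition \ref{prop-conj}. \qed

We give $\ds$ the metric $\cos\alpha\,(ds^2+d\alpha^2)$, whose area form is
$\mu$. On $C'$ it is comparable to $\qf$. Call an unstable curve
\emph{$\delta$-long at $\zeta$} if it is smooth, is tangent to $C'$, and
extends to length $\delta$ on both sides of $\zeta$. For stable curves the
definition is the time reversal of this one.

\begin{lemma}\label{lem-long}
There are sets $E_\delta$ with $\mu(E_\delta)=O(\delta)$ such that almost
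every $\zeta\notin E_\delta$ has stable and unstable manifolds that are
$\delta$-long at $\zeta$.
\end{lemma}

\proof The $\delta$-neighborhood of $S$ in the new metric has measure
$O(\delta)$. Indeed, the region $\cos\alpha\le\sqrt\delta$ has measure
$O(\delta)$. Outside it, the strip $\cos\alpha\approx2^{-j}$ contributes
$O(2^{-j}\cdot2^{j/2}\delta)$, by (\ref{tame}). Hence, for any constant
$C_1$, the set
\[
E_\delta=\{\zeta:\ \mathrm{dist}(T^n\zeta,S)\le C_1\delta\Lambda^{-|n|}
\mbox{ for some }n\in\Z\}
\]
has measure $O(\delta)$.

Take a typical $\zeta\notin E_\delta$, and measure lengths by $\sqrt\qf$. By
(P1) and recurrence, there are arbitrarily large $n$ for which the local
unstable manifold of $T^{-n}\zeta$ has a piece of a fixed size that is
tangent to $C$. So for some $n$ it extends to length $C_2\delta\Lambda^{-n}$
on both sides.

Suppose that we have such a curve of half-length $C_2\delta\Lambda^{-j}$
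through $T^{-j}\zeta$. Apply $T$ to it, moving outward from the center, and
stop when the image has half-length $C_2\delta\Lambda^{-j+1}$. By
(\ref{cone}) the curve is long enough for this. If $\si_T$ were met first,
Lemma \ref{lem-sing}(a) would put $T^{-j}\zeta$ or $T^{-j+1}\zeta$ too close
to $S$, provided $C_1$ is large compared with $C_2$. After $n$ steps we have
a $\delta$-long unstable manifold at $\zeta$, if $C_2$ is large. Time
reversal gives the stable one. \qed

\begin{theorem}\label{thm-erg}
All powers of $\ma$ are ergodic.
\end{theorem}

\proof Fix $m\ge1$. Let $A$ be a superlevel set of the Birkhoff average,
under $\ma^m$, of a continuous function. It suffices to show that every such
$A$ is null or conull. Put $A_i=\ma^iA$ for $i\in\Z/m\Z$.

\medskip
\noindent\emph{Step 1: the sets $A_i$ have finite perimeter.} Forward
averages are constant on stable manifolds, backward averages are constant on
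unstable manifolds, and the two agree almost everywhere. By (P2), Hopf's
argument gives the following. For almost every pair $(\zeta,\zeta')$, if the
unstable manifold of $\zeta$ crosses the stable manifold of $\zeta'$
transversally, then $1_{A_i}(\zeta)=1_{A_i}(\zeta')$.

Consider the strip $V_j=\{2^{-j-1}<\cos\alpha<2^{-j+1}\}$. Let
$\zeta,\zeta'\in V_j\setminus E_\delta$ be at Euclidean distance less than
$t:=c_1 2^{j/2}\delta$, where $c_1$ is a small constant and $\delta$ is small
depending on $j$. Their $\delta$-long manifolds have slopes in $[c^{-1},c]$
and $[-c,-c^{-1}]$, so they cross. Writing $|\cdot|$ for Euclidean area, we
get
\[
\iint_{\zeta,\zeta'\in V_j,\ |\zeta-\zeta'|<t}
|1_{A_i}(\zeta)-1_{A_i}(\zeta')|\,d\zeta\,d\zeta'
\le2\pi t^2\,|E_\delta\cap V_j| .
\]
So the mollification of $1_{A_i}$ at scale $t$ has a gradient whose $L^1$
norm, on compact subsets of $V_j$, is at most a constant times
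$|E_\delta\cap V_j|/t$. Letting $\delta\to0$, the Euclidean perimeter of
$A_i$ in $V_j$ satisfies
\[
2^{-j/2}\,\mathrm{Per}(A_i;V_j)\le
\mathrm{const}\cdot\liminf_{\delta\to0}\frac{\mu(E_\delta\cap V_j)}{\delta}.
\]
Each point lies in at most two strips. By Fatou's lemma and Lemma
\ref{lem-long}, the sum over $j$ is finite.

Let $\Sigma$ be the set of interior points of $\ds$ where some $A_i$ has
neither density $0$ nor density $1$. By the theorems of De Giorgi and Federer
\cite[Section 3.5]{afp}, the essential boundary of a planar set of locally
finite perimeter is countably rectifiable, and the perimeter measure is
length on it. So $\Sigma$ is countably rectifiable and
\begin{equation}\label{per}
\int_\Sigma\sqrt{\cos\alpha}\;d\mathcal H^1<\infty .
\end{equation}

\medskip
\noindent\emph{Step 2: the perimeter vanishes.} Let $\Sigma^+$ be the part of
$\Sigma$ where the approximate tangent lies in $C$. Two rectifiable sets have
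the same tangent at almost every common point. So by Lemma
\ref{lem-sing}(b), $\Sigma^+\cap\si_T$ has zero length.

Off $\si_T$, the map $T$ is injective and locally equal to a smooth iterate
of $\ma$. It therefore permutes the $A_i$ locally and preserves $\Sigma$. By
(\ref{cone}) it sends almost all of $\Sigma^+$ into $\Sigma^+$, and
\[
\int_{\Sigma^+}\sqrt\qf\ \ge\ \int_{T\Sigma^+}\sqrt\qf\ \ge\
\Lambda\int_{\Sigma^+}\sqrt\qf .
\]
These integrals are finite by (\ref{per}), so they vanish. As $\qf>0$ along
$T\Sigma^+$, this set has zero length, and so does $\Sigma^+$. Time reversal
exchanges $C$ with the complementary cone and $T$ with $T^{-1}$, so the rest
of $\Sigma$ has zero length as well. Hence each $1_{A_i}$ is almost
everywhere constant over each disc.

\medskip
\noindent\emph{Step 3: $m=1$.} Extend $A$ to a flow-invariant subset
$\tilde A$ of $\mathrm{int}\,\Omega\times S^1$. Follow the trajectory of a
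point of this manifold, going straight on at tangencies. Unless it first
slides onto a floor, it hits a disc transversally in finite time, and up to
that time it depends continuously on the initial condition. All nearby
trajectories then hit the same disc. By Step 2, $1_{\tilde A}$ is almost
everywhere constant near the given point.

The exceptional points lie on the backward continuations of the floors. These
form finitely many segments, which cannot disconnect a connected
three-dimensional manifold. So $A$ is null or conull, and $\ma$ is ergodic.

\medskip
\noindent\emph{Step 4: $m>1$.} Let $a_i(D)$ be the value of $1_{A_i}$ over
the disc $D$. If a free flight joins $D$ to $D'$, then $a_{i+1}(D')=a_i(D)$.
Three mutually adjacent discs give closed chains of two flights and of three
flights. For such a disc, $a_i(D)$ is therefore independent of $i$. The
$\ma$-invariant sets $\bigcap_iA_i$ and $\bigcup_iA_i$ thus agree over $D$.
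By Step 3 they are both null or both conull, and the same is true of $A$.
\qed

The billiard flow is a suspension of $\ma$, so it is ergodic. By (P3), $\ma$
is Bernoulli. Together with Theorem \ref{thm-hyp}, this proves Theorem
\ref{thm-main}.

\end{document}
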